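\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\bS}{\mathbb S}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ax}{ax}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Rigidity of isoaxial Fuchsian groups via derivations}
\author{Claude}
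\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been conjectured that two lattices in $\PSL_2(\R)$ with the same set
of axes are commensurable. This was known for pairs of arithmetic lattices,
by Long and Reid, and for almost every closed hyperbolic surface, by McShane.

We prove the conjecture whenever one of the lattices has a transcendental
trace, and hence for all but countably many pairs up to conjugacy. Under the
same hypothesis, the common fixed points of two incommensurable lattices lie
in a closed set of measure zero. More generally, an algebraic function which
matches fixed points of the two lattices along a set whose closure has
positive measure is a commensurating M\"obius map. We also prove the
conjecture for lattices with a non-trivial discrete Galois conjugate. The
remaining countably many cases are not settled here.

The main point is that every derivation of the field $\R$ becomes continuous
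when it is restricted to the fixed points of a lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Ga$ be a Fuchsian group, that is, a discrete subgroup of
$G=\PSL_2(\R)$, acting on the upper half-plane $\bH^2$ and on its boundary
$\bS^1=\R\cup\{\infty\}$. We write $\ax(\Ga)$ for the set of axes of
hyperbolic elements of $\Ga$; these are the lifts of the closed geodesics of
$\Ga\backslash\bH^2$. Two Fuchsian groups $\Ga,\Ga'$ are \emph{isoaxial} if
$$\ax(\Ga)=\ax(\Ga'),$$
and \emph{commensurable} if $\Ga\cap\Ga'$ has finite index in both.
Commensurable groups are isoaxial. The conjecture that the converse holds for
finitely generated non-elementary groups goes back to the work of Mess
\cite{Mess} and of Long and Reid \cite{LR1}; see \cite{McShane}. The same
question for Kleinian groups is due to Anderson (cf.\ \cite{YJ}). No relation
is assumed between the translation lengths of the two groups along a common
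axis, so it is not even clear that they have a non-trivial element in common.

Three cases are known. Mess proved the conjecture when the limit set is not
all of $\bS^1$ (see \cite[Section 2.1]{McShane}), which reduces it to
lattices. Long and Reid \cite{LR1} proved it when both lattices are
arithmetic. McShane \cite{McShane} proved it for almost every point in the
Teichm\"uller space of a closed surface. He uses an intersection angle of
closed geodesics which has finite multiplicity, and finds one by discarding
the zero sets of countably many analytic functions on Teichm\"uller space.

We call a lattice $\Ga<G$ \emph{transcendental} if $\tr^2\ga$ is a
transcendental number for at least one $\ga\in\Ga$. By Lindemann's theorem,
this holds for instance if some closed geodesic has length $1$. A lattice is
determined up to conjugacy in $\PGL_2(\R)$ by finitely many traces, so all
but countably many conjugacy classes of lattices are transcendental.

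\subsection*{Axes and cusps}
Our main result proves the conjecture for all of these lattices. Cusps and
torsion are allowed.

\begin{theorem}\label{main}
Let $\Ga<G$ be a transcendental lattice, and let $\Ga'<G$ be a finitely
generated Fuchsian group. If $\ax(\Ga)=\ax(\Ga')$, then $\Ga$ and $\Ga'$ are
commensurable.

The same conclusion holds if $\Ga$ and $\Ga'$ have the same set of hyperbolic
fixed points, or the same non-empty set of parabolic fixed points.
\end{theorem}

\begin{corollary}\label{countable}
Up to simultaneous conjugation, there are at most countably many pairs of
isoaxial, incommensurable lattices in $G$.
\end{corollary}

\subsection*{Algebraic maps between fixed points}
A much weaker coincidence already forces commensurability. Denote by
$\Fix(\Ga)\subset\bS^1$ the set of fixed points of the hyperbolic and
parabolic elements of $\Ga$. A real analytic function $\varphi$ on an
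interval is \emph{algebraic} if $P(x,\varphi(x))\equiv0$ for some non-zero
$P\in\R[x,y]$.

\begin{theorem}\label{curve}
Let $\Ga_1,\Ga_2<G$ be lattices with $\Ga_1$ transcendental, and let
$\varphi:I\to\R$ be a non-constant algebraic function on an open interval.
If the closure of
\begin{equation}\label{Z}
\{x\in I\cap\Fix(\Ga_1):\varphi(x)\in\Fix(\Ga_2)\}
\end{equation}
has positive Lebesgue measure, then $\varphi$ is the restriction of some
$k\in\PGL_2(\R)$, and $k\Ga_1k^{-1}$ is commensurable with $\Ga_2$.
\end{theorem}

The case $\varphi=\id$ reads as follows.

\begin{corollary}\label{null}
Let $\Ga_1,\Ga_2<G$ be incommensurable lattices, at least one of which is
transcendental. Then the closure of $\Fix(\Ga_1)\cap\Fix(\Ga_2)$ has Lebesgue
measure zero. In particular, so does the limit set of $\Ga_1\cap\Ga_2$.
\end{corollary}

\begin{remark}
Transcendence cannot be dropped from Theorem \ref{curve}, from Corollary
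\ref{null}, or from the assertion on parabolic fixed points in Theorem
\ref{main}.
\begin{enumerate}
\item The set $\Fix(\PSL_2(\Z))$ consists of $\infty$ and the real numbers of
degree at most two over $\Q$. It is mapped into itself by $x\mapsto x^2$.
\item The pseudomodular groups of Long and Reid \cite{LR2} are lattices which
are not commensurable with $\PSL_2(\Z)$ and whose set of parabolic fixed
points is $\Q\cup\{\infty\}$.
\end{enumerate}
\end{remark}

\subsection*{Galois conjugates}
A field automorphism $\sigma$ of $\C$ acts on $\PSL_2(\C)$ entrywise. The next
theorem applies to some of the lattices with algebraic traces. For example,
those to which it applies are dense in the Teichm\"uller space of the
once-punctured torus (Remark \ref{torus}).

\begin{theorem}\label{galois}
Let $\Ga<G$ be a lattice. Suppose that there is a field automorphism $\sigma$
of $\C$ such that $\sigma(\Ga)$ is discrete and
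$\sigma(\tr^2\ga)\ne\tr^2\ga$ for some $\ga\in\Ga$. Then every finitely
generated Fuchsian group isoaxial with $\Ga$ is commensurable with $\Ga$.
\end{theorem}

\subsection*{On the proof of Theorem \ref{main}}
As in \cite{Mess} and \cite{McShane}, we show that the stabilizer of
$\ax(\Ga)$ is discrete. The difficulty is that $\ax(\Ga)$ is dense in the
space of geodesics, so its stabilizer has no evident reason to be closed. We
lift $\Fix(\Ga)$ to the tangent bundle $T\bS^1$, where its closure is a curve.

Choose a derivation $\partial$ of the field $\R$ with
$\partial(\tr^2\ga)\ne0$ for some $\ga\in\Ga$.
\begin{enumerate}
\item The function $\partial:\R\to\R$ is nowhere continuous. Nevertheless, its
restriction to $\Fix(\Ga)$ extends to a continuous vector field $X$ on
$\bS^1$. This vector field is not smooth (Theorem \ref{field}).
\item By the chain rule for $\partial$, a M\"obius map preserving $\ax(\Ga)$
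preserves $X$ up to a quadratic polynomial. This is a closed condition. Since
$X$ is not smooth, it defines a discrete group (Proposition \ref{discrete}).
\end{enumerate}
Theorem \ref{curve} is obtained by magnifying $X$ at density points, on two
successive scales.

Two ingredients of (1) are classical: a derivation of the coefficient field
gives an infinitesimal deformation of a linear group, and an infinitesimal
deformation of a Fuchsian lattice preserving its cusps has a continuous
vector field on $\bS^1$ as a potential (cf.\ \cite{Ahlfors}). What we add is
that this potential agrees with the derivation at the fixed points. In the
proof of Theorem \ref{galois}, the graph of $X$ is replaced by the graph of
the boundary map of $\sigma$, which is invariant under the self-joining
$(\id\times\sigma)(\Ga)$. Such graphs are used for a different rigidity
problem by Kim and Oh \cite{KO}.

\subsection*{Question}
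We do not prove the conjecture in full. It remains open for pairs of lattices
with algebraic traces which are not both arithmetic and to which Theorem
\ref{galois} does not apply. Derivations give no information about such
lattices. Is the stabilizer of $\ax(\Ga)$ discrete when $\Ga$ is a
non-arithmetic lattice contained in $\PSL_2(\Q)$?

\section{Continuity of derivations on fixed points}

A \emph{derivation} of $\R$ is an additive map $\partial:\R\to\R$ with
$\partial(xy)=x\,\partial y+y\,\partial x$. For every transcendental
$\tau\in\R$ there is one with $\partial\tau=1$. Indeed, complete $\tau$ to a
transcendence basis $B$, take the partial derivative in $\tau$ on $\Q(B)$,
and extend it to the algebraic extension $\R$ of $\Q(B)$. We fix a derivation
$\partial$ throughout this section.

By a \emph{vector field} we mean any section of $T\bS^1$, not necessarily
continuous. On $\R$ we identify it with a function, so that the pullback by a
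local diffeomorphism $g$ is
$$g^*v(x)=v(g(x))/g'(x).$$
We put $g_*=(g^{-1})^*$. The Lie algebra $\fg$ of $G$ is identified with the
space of smooth vector fields which are polynomials of degree at most two on
$\R$; it is invariant under $\PGL_2(\R)$. We regard $\partial$ itself as a
vector field $D$, by setting
$$D(x)=\partial x\quad\text{for }x\in\R,\qquad D(\infty)=0.$$

This section is devoted to the following theorem.

\begin{theorem}\label{field}
Let $\Ga<G$ be a lattice. There is a unique continuous vector field $X=X_\Ga$
on $\bS^1$ such that
$$X=D\quad\text{on }\Fix(\Ga).$$
It has the following properties.
\begin{enumerate}
\item $\ga^*X-X\in\fg$ for every $\ga\in\Ga$.
\item $X$ is locally H\"older continuous of every exponent less than $1$.
\item If $\ga\in\Ga$ is hyperbolic and $\partial(\tr^2\ga)\ne0$, then $X$ is
not differentiable at either fixed point of $\ga$.
\end{enumerate}
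\end{theorem}

\subsection*{An affine space of vector fields}

\begin{lemma}\label{chain}
For every $g\in\PGL_2(\R)$, we have $g^*D-D\in\fg$.
\end{lemma}

\begin{proof}
The elements with this property form a subgroup. If $g(x)=ax+b$, then on $\R$
\begin{equation}\label{affine}
(g^*D-D)(x)=\frac{(\partial a)x+\partial b}{a},
\end{equation}
and both sides, as vector fields, vanish at $\infty$. If $g(x)=1/x$, then
$g^*D=D$, because $\partial(1/x)=-\partial x/x^2$ and $D$ vanishes at $0$ and
$\infty$. These maps generate $\PGL_2(\R)$.
\end{proof}

Thus $G$ acts by affine transformations $v\mapsto g_*v$ on the
three-dimensional affine space
$$\cA=D+\fg.$$

For $z\in\bH^2$, let $|\cdot|_z$ be the norm on $T\bS^1$ given by the visual
metric from $z$. For $z=x+iy$, $\xi\in\R$ and $w\in T_\xi\bS^1$, it is
\begin{equation}\label{visual}
|w|_z=\frac{2y|w|}{(\xi-x)^2+y^2}.
\end{equation}
For $v\in\fg$, put $\|v\|_z=\sup_{\xi\in\bS^1}|v(\xi)|_z$. Then
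$\|g_*v\|_{gz}=\|v\|_z$ for $g\in G$, and
$\|v\|_z\le e^{d(z,z')}\|v\|_{z'}$.

\begin{lemma}\label{section}
Let $\Ga<G$ be a torsion-free lattice. There are a smooth $\Ga$-equivariant
map $\Phi:\bH^2\to\cA$ and a constant $C_0$ such that:
\begin{enumerate}
\item $\|d\Phi_z(w)\|_z\le C_0$ for every unit vector $w\in T_z\bH^2$;
\item for every parabolic fixed point $\xi$ of $\Ga$, we have
$\Phi(z)(\xi)=0$ for all $z$ in some horoball based at $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equivariant maps are sections of the flat bundle
$\Ga\backslash(\bH^2\times\cA)$ over $\Ga\backslash\bH^2$. The stabilizer of a
parabolic fixed point $\xi$ is generated by $gug^{-1}$, where $u(x)=x+1$,
$g\in G$ and $g(\infty)=\xi$. By \eqref{affine}, it fixes $g_*D\in\cA$. This
gives a flat section over a neighborhood of the corresponding cusp, and
$(g_*D)(\xi)=0$. As the fibers are affine, a partition of unity gives a smooth
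global section which agrees with these flat sections on smaller cusp
neighborhoods. Then (2) holds. Since $d\Phi$ has compact support modulo $\Ga$,
so does (1).
\end{proof}

\subsection*{Proof of Theorem \ref{field}}
Uniqueness follows from the density of $\Fix(\Ga)$. So does (1), since
$\ga^*X-X$ agrees on $\Fix(\Ga)$ with $\ga^*D-D\in\fg$. Passing to a subgroup
of finite index does not change $\Fix(\Ga)$, so in Steps 1--3 we may assume
that $\Ga$ is torsion-free. Let $\Phi$ be as in Lemma \ref{section}.

\medskip
\noindent{\bf Step 1: an invariant vector field.}
Let $(z_s)_{s\ge0}$ be the unit speed ray from $z\in\bH^2$ to $\xi\in\bS^1$.
On $T_\xi\bS^1$ we have $|\cdot|_z=e^{-s}|\cdot|_{z_s}$, and hence
$$\Big|\frac{d}{ds}\Phi(z_s)(\xi)\Big|_z\le C_0e^{-s}.$$
Therefore the limit
$$E(\xi)=\lim_{s\to\infty}\Phi(z_s)(\xi)$$
exists. Another ray $(z'_s)$ to $\xi$ stays at bounded distance from $(z_s)$.
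So $\|\Phi(z_s)-\Phi(z_s')\|_{z_s}$ is bounded, and
$|\Phi(z_s)(\xi)-\Phi(z'_s)(\xi)|_z=O(e^{-s})$. Thus $E(\xi)$ does not depend
on the ray. It follows that $E$ is a $\Ga$-invariant vector field.

Put $X=D-E$ and $Q_z=D-\Phi(z)\in\fg$. Integrating the bound above gives
\begin{equation}\label{approx}
|X(\xi)-Q_z(\xi)|_z\le C_0\qquad\text{for all }z\in\bH^2,\ \xi\in\bS^1.
\end{equation}

\medskip
\noindent{\bf Step 2: $X=D$ on $\Fix(\Ga)$.}
If $\xi$ is fixed by a hyperbolic $\ga\in\Ga$, then $E(\xi)$ is fixed by the
derivative of $\ga$ on $T_\xi\bS^1$. This derivative is not the identity, so
$E(\xi)=0$. If $\xi$ is a parabolic fixed point, then $E(\xi)=0$ by Lemma
\ref{section}(2).

\medskip
\noindent{\bf Step 3: $X$ is H\"older continuous.}
By \eqref{visual} and the equivalence of norms on quadratic polynomials, there
is an absolute constant $C_1$ such that
$$|v'(\xi)|\le C_1\|v\|_{x+iy}\qquad\text{for }v\in\fg,\ |\xi-x|\le y.$$
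Let $x$ range over a bounded set, and let $0<y\le1$ and $\xi\in[x,x+y]$.
Integrating along the segment from $x+i$ to $x+iy$, we obtain
$$|Q_{x+iy}'(\xi)|\le|Q'_{x+i}(\xi)|+C_0C_1\log(1/y).$$
Moreover, $|X(\xi)-Q_{x+iy}(\xi)|\le C_0y$ by \eqref{visual} and
\eqref{approx}. Hence
$$|X(x+y)-X(x)|=O\big(y(1+\log(1/y))\big).$$
Lemma \ref{section}(1) and \eqref{approx} do not depend on the choice of a
M\"obius coordinate, so the same argument applies near $\infty$. This proves
the existence of $X$, and (2).

\medskip
\noindent{\bf Step 4: $X$ is not differentiable.}
Let $\ga$ be as in (3), and let $\xi$ be one of its fixed points. Write
$\ga=gmg^{-1}$ with $g(0)=\xi$ and $m(x)=\lambda x$. As
$\tr^2\ga=\lambda+2+\lambda^{-1}$, we have $\partial\lambda\ne0$. The vector
field
$$Y=g^*X-(g^*D-D)$$
is continuous by Lemma \ref{chain}, and it equals $D$ on the dense
$m$-invariant set $g^{-1}\Fix(\Ga)$. So \eqref{affine} gives
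$$\lambda^{-1}Y(\lambda x)-Y(x)=\frac{\partial\lambda}{\lambda}\,x
\qquad\text{for all }x\in\R.$$
If $X$ were differentiable at $\xi$, then $Y$ would be differentiable at $0$,
and the left side would have derivative $0$ there. This contradiction proves
(3). \qed

\section{Discreteness of stabilizers and Proof of Theorem \ref{main}}

Let $\Ga<G$ be a transcendental lattice, and choose $\ga_0\in\Ga$ with
$\tr^2\ga_0$ transcendental. It is hyperbolic, since parabolic elements and
elements of finite order have algebraic traces. Fix a derivation with
$\partial(\tr^2\ga_0)\ne0$, let $X=X_\Ga$, and set
\begin{equation}\label{N}
N=\{g\in\PGL_2(\R):g^*X-X\in\fg\}.
\end{equation}

\begin{proposition}\label{discrete}
The set $N$ is a discrete group containing $\Ga$ with finite index. It
contains every $g\in\PGL_2(\R)$ which maps a dense subset of $\Fix(\Ga)$ into
$\Fix(\Ga)$.
\end{proposition}

\begin{proof}
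As $\fg$ is invariant, $N$ is a group. It is closed because $X$ is continuous
and $\fg$ has finite dimension. It contains $\Ga$ by Theorem \ref{field}(1).
The Lie algebra of $N$ is invariant under the Zariski dense group $\Ga$, so it
is $0$ or $\fg$.

In the second case, $x\mapsto X(x+t)-X(x)$ is a polynomial of degree at most
two for every $t\in\R$. Averaging in $t$ against a smooth bump function, we
see that $X$ differs from a smooth function on $\R$ by a polynomial. This
contradicts Theorem \ref{field}(3), since $\ga_0$ has a fixed point in $\R$.
Hence $N$ is discrete, and the lattice $\Ga$ has finite index in it.

Finally, suppose that $g$ maps a dense subset $S\subset\Fix(\Ga)$ into
$\Fix(\Ga)$. On $S$, the continuous vector field $g^*X-X$ agrees with
$g^*D-D$, which lies in $\fg$ by Lemma \ref{chain}. So they agree everywhere,
and $g\in N$.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
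Isoaxial groups have the same hyperbolic fixed points. Under each of the
hypotheses, then, $\Ga'$ preserves a dense subset of $\Fix(\Ga)$ which is
contained in the limit set of $\Ga'$. By Proposition \ref{discrete},
$\Ga'<N$. A finitely generated Fuchsian group with limit set $\bS^1$ is a
lattice \cite[Chapter 10]{Beardon}. Hence both $\Ga$ and $\Ga'$ have finite
index in $N$. \qed

\subsection*{Proof of Corollary \ref{countable}}
Let $(\Ga,\Ga')$ be such a pair. By Theorem \ref{main}, $\Ga$ lies in one of
countably many conjugacy classes. The hyperbolic fixed points of $\Ga$ form a
countable set. Its stabilizer in $G$ is countable, because a M\"obius map is
determined by the images of three points. This stabilizer has only countably
many finitely generated subgroups, and $\Ga'$ is one of them. \qed

\section{Magnification at density points and Proof of Theorem \ref{curve}}

Let $\Ga_1,\Ga_2<G$ be lattices with $\Ga_1$ transcendental. Choose $\partial$
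for $\Ga_1$ as in the previous section, and let $X_i=X_{\Ga_i}$, both taken
with respect to this derivation. Let $N$ be the discrete group \eqref{N}
defined by $X_1$, and put
$$\cC=\{k\in\PGL_2(\R):k^*X_2-X_1\in\fg\}.$$
By Theorem \ref{field}(1), $\Ga_2\cC\Ga_1=\cC$. If $k\in\cC$, then $\cC=kN$,
and $k^{-1}\Ga_2k$ is a lattice contained in $N$. Consequently,
\begin{equation}\label{finite}
\Ga_2\backslash\cC\text{ is finite, and }k\Ga_1k^{-1}
\text{ is commensurable with }\Ga_2\text{ for all }k\in\cC.
\end{equation}

We will deduce Theorem \ref{curve} from the following analytic statement.

\begin{proposition}\label{local}
Let $\varphi$ and $r$ be real analytic functions on an open interval
containing a compact interval $J$, with $\varphi'>0$. Suppose that
$$\varphi^*X_2-X_1=r$$
on a compact set $F\subset J$ of positive measure. Then $\varphi$ is the
restriction of an element of $\cC$.
\end{proposition}

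For $x\in\R$ and $y>0$, define $a_{x,y}\in G$ by $a_{x,y}(t)=x+yt$. For
$x\in J$, put
$$b_{x,y}=a_{\varphi(x),\,\varphi'(x)y}.$$
As $y\to0$, we have
\begin{equation}\label{tangent}
b_{x,y}^{-1}\circ\varphi\circ a_{x,y}\to\id
\end{equation}
in $C^1$ on bounded intervals, uniformly in $x\in J$. We write $|\cdot|$ for
the Lebesgue measure of a subset of $\R$.

\subsection*{Limits of magnifications}

\begin{lemma}\label{zoom}
In the setting of Proposition \ref{local}, let $x_n\in J$ and $y_n\to0$, and
write $a_n=a_{x_n,y_n}$ and $b_n=b_{x_n,y_n}$. Suppose that
\begin{enumerate}
\item the distance from $t$ to $a_n^{-1}F$ tends to $0$ for every $t\in\R$;
\item $\ga_na_n\to g$ and $\delta_nb_n\to h$ in $G$, for some $\ga_n\in\Ga_1$
and $\delta_n\in\Ga_2$.
\end{enumerate}
Then $hg^{-1}\in\cC$.
\end{lemma}

\begin{proof}
Since $X_2$ is locally H\"older of exponent $3/4$, we have, uniformly in
$x\in J$ as $s\to0$,
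$$\frac{X_2(\varphi(x+s))}{\varphi'(x+s)}
=\frac{X_2(\varphi(x)+\varphi'(x)s)}{\varphi'(x)}
-\frac{X_2(\varphi(x))\varphi''(x)}{\varphi'(x)^2}\,s+O(|s|^{3/2}).$$
Also $r(x+s)=r(x)+r'(x)s+O(s^2)$. Take $x=x_n$ and $s=y_nt$, and divide by
$y_n$. We obtain affine functions $\ell_n$ such that
$$b_n^*X_2-a_n^*X_1=\ell_n+o(1)\quad\text{on }a_n^{-1}F,$$
uniformly on bounded sets. By Theorem \ref{field}(1), there are therefore
$q_n\in\fg$ such that
$$W_n:=(\delta_nb_n)^*X_2-(\ga_na_n)^*X_1=q_n+o(1)\quad\text{on }a_n^{-1}F,$$
in the same sense. By (2), $W_n$ converges locally uniformly on $\R$ to
$W=h^*X_2-g^*X_1$. Evaluating at points of $a_n^{-1}F$ which tend to $-1$, $0$
and $1$, we see that $q_n$ converges to some $q\in\fg$. By (1), $W=q$ on $\R$,
and hence on $\bS^1$. Pulling back by $g^{-1}$ gives $hg^{-1}\in\cC$.
\end{proof}

To verify condition (2), we use the well-known non-divergence of expanding
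horocyclic arcs. We include the usual thickening argument.

\begin{lemma}\label{nondiv}
Let $\Ga<G$ be a lattice, $\Omega\subset G$ a compact set, $J\subset\R$ a
compact interval and $\varepsilon>0$. There is a compact set
$K\subset\Ga\backslash G$ such that
$$|\{x\in J:\Ga ga_{x,y}\notin K\}|<\varepsilon
\qquad\text{for all }g\in\Omega,\ 0<y\le1.$$
\end{lemma}

\begin{proof}
Let $B\subset G$ be the set of maps $t\mapsto\lambda t/(1+ct)$ with
$1/2\le\lambda\le2$ and $|c|\le1$, equipped with the measure $d\lambda\,dc$.
For $y\le1$ we have $a_{0,y}^{-1}Ba_{0,y}\subset B$, so
$a_{x,1}Ba_{0,y}\subset a_{x,y}B$. Let $m$ be the invariant probability
measure on $\Ga\backslash G$. The map $(x,\beta)\mapsto a_{x,1}\beta$ is the
restriction to $J\times B$ of a chart of $G$. Hence the image of the product
measure on $J\times B$ under
$$(x,\beta)\mapsto\Ga ga_{x,1}\beta a_{0,y}$$
is at most $Cm$, where $C$ is independent of $g\in\Omega$ and of $y$.

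Let $K_0\subset\Ga\backslash G$ be compact, and put $K=K_0B^{-1}$. If
$\Ga ga_{x,y}\notin K$, then the image of $\{x\}\times B$ misses $K_0$. So the
set in the statement has measure at most $C(1-m(K_0))$, which is less than
$\varepsilon$ when $K_0$ is large.
\end{proof}

\subsection*{Proof of Proposition \ref{local}}
By the Lebesgue density theorem and Egorov's theorem, there is a set
$F_0\subset F$ of positive measure such that
$$|F\cap[x-s,x+s]|/2s\to1\quad\text{as }s\to0,
\quad\text{uniformly in }x\in F_0.$$
Condition (1) of Lemma \ref{zoom} then holds whenever $x_n\in F_0$ and
$y_n\to0$. Suppose, for a contradiction, that $\varphi$ is not the restriction
of an element of $\cC$.

\medskip
\noindent{\bf Step 1: approximation of $\varphi$ by elements of $\cC$.}
Apply Lemma \ref{nondiv} to $\Ga_1$ and $J$, and to $\Ga_2$ and $\varphi(J)$.
As $\varphi$ is bi-Lipschitz on $J$, we get compact sets
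$K_i\subset\Ga_i\backslash G$ such that, for every $n\ge1$, the set
$$\{x\in F_0:\Ga_1a_{x,1/n}\in K_1,\ \Ga_2a_{\varphi(x),1/n}\in K_2\}$$
has measure at least $|F_0|/2$. The points lying in infinitely many of these
sets form a set of positive measure. Choose among them a density point $\xi$
of $F_0$.

Note that $b_{\xi,y}=a_{\varphi(\xi),y}\,a_{0,\varphi'(\xi)}$. So there are
$y_n\to0$, $\ga_n\in\Ga_1$ and $\delta_n\in\Ga_2$ such that, with
$a_n=a_{\xi,y_n}$ and $b_n=b_{\xi,y_n}$, the limits $g=\lim\ga_na_n$ and
$h=\lim\delta_nb_n$ exist in $G$. By Lemma \ref{zoom},
$$k_n:=\delta_n^{-1}hg^{-1}\ga_n\in\cC.$$
We have
$a_n^{-1}k_n^{-1}b_n=(\ga_na_n)^{-1}gh^{-1}(\delta_nb_n)\to e$. Together with
\eqref{tangent}, this gives
$$\psi_n:=a_n^{-1}k_n^{-1}\circ\varphi\circ a_n\to\id
\quad\text{in }C^1([-2,2]).$$
By our assumption and the analyticity of $\varphi$, we have $\psi_n\ne\id$.

\medskip
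\noindent{\bf Step 2: the leading term of the error.}
We claim that, along a subsequence, there are $s_n>0$ tending to $0$ and a
non-zero polynomial $R$ such that
\begin{equation}\label{leading}
(\psi_n(t)-t)/s_n\to R(t)\quad\text{uniformly on }[-1,1].
\end{equation}
Let $\mu\in G$ have the same $2$-jet as $\varphi$ at $\xi$. Write
$\psi_n=u_n\circ\theta_n$, where
$$u_n=a_n^{-1}k_n^{-1}\mu a_n\in G,\qquad
\theta_n=a_n^{-1}\mu^{-1}\circ\varphi\circ a_n.$$
Since $b_n^{-1}\mu a_n\to e$, we have $u_n\to e$. So $u_n$ is the time-one map
of some $v_n\in\fg$ with $v_n\to0$, and
$$u_n(t)=t+v_n(t)+O(\|v_n\|^2)\quad\text{on }[-2,2],$$
for any fixed norm on $\fg$. If $\varphi\ne\mu$, then
$\mu^{-1}\varphi(\xi+s)=\xi+s+cs^j+O(s^{j+1})$ for some $j\ge3$ and $c\ne0$.
Hence
$$\theta_n(t)=t+\eta_n(t^j+o(1)),\qquad\eta_n=cy_n^{j-1}.$$
If $\varphi=\mu$, the same formula for $\theta_n$ holds with $j=3$ and
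$\eta_n=0$. Put $s_n=\|v_n\|+|\eta_n|$, which is positive because
$\psi_n\ne\id$. Then
$$\psi_n(t)-t=v_n(t)+\eta_nt^j+o(s_n)\quad\text{on }[-1,1].$$
Along a subsequence, \eqref{leading} holds with $R(t)=v(t)+\eta t^j$, where
$v\in\fg$ and $\|v\|+|\eta|=1$. As $j\ge3$, we have $R\ne0$.

\medskip
\noindent{\bf Step 3: magnification at the scale of the error.}
Choose a compact interval $J'\subset[-1,1]$ of positive length on which $R$
does not vanish. Apply Lemma \ref{nondiv} to $\Ga_1$, the compact set
$\{\ga_na_n\}\cup\{g\}$, the interval $J'$ and $\varepsilon=|J'|/2$. Let
$\widetilde K\subset G$ be a compact set whose image in $\Ga_1\backslash G$
contains the resulting set $K$. Since $N$ is discrete, there is $\tau>0$ such
that
\begin{equation}\label{gap}
g'\,a_{\tau R(t),1}\,g'^{-1}\notin N
\qquad\text{for all }g'\in\widetilde K,\ t\in J'.
\end{equation}
Indeed, these elements are non-trivial, and they tend uniformly to $e$ as
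$\tau\to0$.

Put $w_n=s_n/\tau$, so that $w_n\to0$. Since $\xi$ is a density point of
$F_0$, we have $|J'\smallsetminus a_n^{-1}F_0|\to0$. So for large $n$ there is
$t_n\in J'$ with
$$x_n:=a_n(t_n)\in F_0\qquad\text{and}\qquad\Ga_1a_na_{t_n,w_n}\in K.$$
Set $a_n'=a_na_{t_n,w_n}=a_{x_n,y_nw_n}$ and $b_n'=b_{x_n,y_nw_n}$. Passing to
a subsequence, we may assume that $t_n\to t_\infty\in J'$, and that
$\ga'_na'_n\to g'\in\widetilde K$ for some $\ga_n'\in\Ga_1$.

By \eqref{leading} and the convergence $\psi_n'\to1$,
$$\big(a_n'^{-1}k_n^{-1}\circ\varphi\circ a'_n\big)(t)
=\frac{\psi_n(t_n+w_nt)-t_n}{w_n}\to t+\tau R(t_\infty)$$
for every $t\in\R$. Comparing this with \eqref{tangent} at three values of
$t$, we find that
$$M_n:=a_n'^{-1}k_n^{-1}b'_n\to u:=a_{\tau R(t_\infty),1}\quad\text{in }G.$$
The elements $k_n\ga_n'^{-1}$ lie in $\cC$. By \eqref{finite}, after passing
to a subsequence there are $\delta_n'\in\Ga_2$ and $k'\in\cC$ with
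$\delta'_nk_n\ga_n'^{-1}=k'$ for all $n$. Then
$$\delta_n'b_n'=k'(\ga_n'a_n')M_n\to k'g'u.$$
Lemma \ref{zoom}, applied to $a_n'$ and $b_n'$, gives
$k'g'ug'^{-1}\in\cC=k'N$. Hence $g'ug'^{-1}\in N$, which contradicts
\eqref{gap}. \qed

\subsection*{Proof of Theorem \ref{curve}}
Let $Z$ be the set \eqref{Z}. Choose a non-zero $P\in\R[x,y]$ with
$P(x,\varphi(x))\equiv0$ whose degree in $y$ is minimal. Neither
$P_y(x,\varphi(x))$ nor $\varphi'(x)$ vanishes identically, so their zeros are
isolated in $I$. There is thus a compact interval $J\subset I$, containing
none of these zeros, such that $F=\overline Z\cap J$ has positive measure. We
may assume that $\varphi'>0$ on $J$; otherwise, replace $\varphi$ by
$-\varphi$ and conjugate $\Ga_2$ by $x\mapsto-x$.

Let $P^\partial$ be the polynomial obtained by applying $\partial$ to the
coefficients of $P$. Apply $\partial$, and separately $d/dx$, to the equation
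$P(x,\varphi(x))=0$. We get
$$P^\partial+P_x\,\partial x+P_y\,\partial(\varphi(x))=0
\qquad\text{and}\qquad P_x+P_y\,\varphi'(x)=0,$$
where the polynomials are evaluated at $(x,\varphi(x))$. Hence, near $J$,
$$\varphi^*D-D=r,\qquad\text{where}\quad
r(x)=-\frac{P^\partial(x,\varphi(x))}{P_y(x,\varphi(x))\,\varphi'(x)}$$
is analytic. By Theorem \ref{field}, $\varphi^*X_2-X_1=r$ at all points of $Z$
near $J$, and by continuity on $F$. By Proposition \ref{local}, $\varphi$
agrees near $J$, and hence on $I$, with some $k\in\cC$. The theorem now
follows from \eqref{finite}. \qed

\section{Discrete Galois conjugates and Proof of Theorem \ref{galois}}

We use the existence of Cannon--Thurston maps for surface groups, in the
following form. For Fuchsian and quasi-Fuchsian images it is classical.

\begin{theorem}[Mj \cite{Mj}]\label{CT}
Let $\Ga_0<G$ be a torsion-free lattice, and let $\rho:\Ga_0\to\PSL_2(\C)$ be
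a discrete faithful representation such that $\rho(\ga)$ is parabolic if and
only if $\ga$ is. Then there is a continuous $\rho$-equivariant map
$f:\bS^1\to\C\cup\{\infty\}$.
\end{theorem}

Let $\Ga$ and $\sigma$ be as in Theorem \ref{galois}, and let $\Ga_0<\Ga$ be a
torsion-free subgroup of finite index. Parabolicity is expressed by
$\tr^2=4$, so Theorem \ref{CT} applies to $\rho=\sigma|_{\Ga_0}$. Let $f$ be
the resulting map.

The map $f$ is not constant, since $\sigma(\Ga_0)$ is non-elementary. Nor is
it constant on any interval, since an interval can be expanded by powers of a
hyperbolic element to exhaust the complement of a point. Thus the fibers of
$f$ are closed and nowhere dense. If $\ga\in\Ga_0$ is hyperbolic, then
$\sigma(\ga)$ is loxodromic. Letting $n\to\pm\infty$ in
$f(\ga^nx)=\sigma(\ga)^nf(x)$ for a generic $x$, we see that $f$ maps the two
fixed points of $\ga$ onto those of $\sigma(\ga)$.

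Let $S$ be the stabilizer of $\ax(\Ga)=\ax(\Ga_0)$ in $G$. The following lemma
says that $(\id\times\sigma)(S)$ preserves the graph of $f$.

\begin{lemma}\label{graph}
For every $g\in S$, we have $f\circ g=\sigma(g)\circ f$.
\end{lemma}

\begin{proof}
Put $\sigma(\infty)=\infty$. If $\xi,\eta$ are the fixed points of a
hyperbolic $\ga\in\Ga_0$, then $\sigma(\xi),\sigma(\eta)$ are the fixed points
of $\sigma(\ga)$. Hence $\{f(\xi),f(\eta)\}=\{\sigma(\xi),\sigma(\eta)\}$. The
same applies to $g\xi,g\eta$, and so
$$\{f(g\xi),f(g\eta)\}=\{\sigma(g)f(\xi),\sigma(g)f(\eta)\}.$$
Such pairs $(\xi,\eta)$ are dense in $\bS^1\times\bS^1$. By continuity, the
equality holds for all pairs, and we may take $\xi=\eta$.
\end{proof}

\subsection*{Proof of Theorem \ref{galois}}
A finitely generated Fuchsian group isoaxial with $\Ga$ is a lattice contained
in $S$. So it suffices to show that $S$ is discrete. Suppose it is not. As it
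contains the Zariski dense group $\Ga$, it is then dense in $G$.

Given $g\in G$, choose $g_n\in S$ tending to $g$. Since the fibers of $f$ are
nowhere dense, there are $x_1,x_2,x_3\in\bS^1$ such that the points $f(x_i)$
are distinct and the points $f(gx_i)$ are distinct. By Lemma \ref{graph},
$\sigma(g_n)f(x_i)\to f(gx_i)$. So $\sigma(g_n)$ converges to an element
$\pi(g)\in\PSL_2(\C)$ satisfying
$$f\circ g=\pi(g)\circ f.$$
This equation determines $\pi(g)$. Hence $\pi:G\to\PSL_2(\C)$ is a
homomorphism extending $\sigma|_S$, and the same argument with three points
shows that it is continuous.

The derivative of $\pi$ is non-zero, so its complexification is an
automorphism of $\mathfrak{sl}_2(\C)$, which is necessarily inner. Thus $\pi$
is conjugate to the inclusion. It follows that
$\sigma(\tr^2\ga)=\tr^2\pi(\ga)=\tr^2\ga$ for all $\ga\in\Ga$, contrary to the
hypothesis. \qed

\begin{remark}\label{torus}
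The marked once-punctured torus groups $\langle A,B\rangle$ are parametrized
by the positive solutions $(\tr A,\tr B,\tr AB)$ of $x^2+y^2+z^2=xyz$ (cf.\
\cite{Goldman}). These are the triples
$$\frac{1+u^2+v^2}{uv}\,(1,u,v),\qquad u,v>0.$$
Take $u,v$ totally positive in a real quadratic field, with $u^2\notin\Q$, and
let $\sigma$ extend the non-trivial automorphism of this field. The conjugate
triple is again a positive solution, so $\sigma(\Ga)$ is conjugate to a
Fuchsian group. Moreover, $\sigma$ moves $u^2=\tr^2B/\tr^2A$. Hence Theorem
\ref{galois} applies. Such pairs $(u,v)$ are dense in $\R_{>0}^2$.
\end{remark}

\end{document}
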